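\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\def\L{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\theenumi}{\roman{enumi}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\begin{document}
\title[Asymptotically harmonic spaces]
{Asymptotically harmonic Hadamard manifolds are harmonic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $X$ be a Hadamard manifold, i.e., a complete and simply connected smooth Riemannian manifold of non-positive sectional curvature, and let $\L$ be its Laplace-Beltrami operator. A unit tangent vector $v$ determines a Busemann function $b_v$, and with it the {\em plane waves} $e^{-sb_v}$, $s\in\C$. All plane waves are $\L$-eigenfunctions if $X$ is a product of spaces of the following kinds:

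\begin{enumerate}
\item $\R^n$.
\item a Riemannian symmetric space of noncompact type.
\item a harmonic Hadamard manifold, i.e., one whose volume density in normal coordinates about any point is radial. The Damek-Ricci spaces \cite{DR} are examples.
\end{enumerate}

On symmetric spaces and Damek-Ricci spaces the plane waves are Poisson kernels, and much of the analysis rests on them. They enter the Fourier transform \cite{ACB}, and Camporesi and Kr\"otz \cite{CK} showed that they detect the boundary of the complex crown of a homogeneous harmonic space. So one would like to know all spaces on which they are eigenfunctions.

As $|\nabla b_v|=1$, the condition is that each $\L b_v$ be a constant $h(v)$, the mean curvature of the horospheres of $b_v$. Following \cite{KPP} we then call $X$ {\em weakly asymptotically harmonic}. If $h(v)$ does not depend on $v$, then $X$ is {\em asymptotically harmonic}, a notion introduced by Ledrappier \cite{L}. Harmonicity asks for constant mean curvature of all geodesic spheres, and asymptotic harmonicity only asks this of the spheres of infinite radius. Whether the second condition is really weaker has remained open, see \cite{KPP}, Section 1.2.

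The two conditions are known to agree if $X$ has a compact quotient (\cite{FL}, \cite{BFL}, \cite{BCG}, \cite{Z}), if $X$ is homogeneous and Einstein \cite{He}, and in dimension three (\cite{HKS}, \cite{SS}). Without such assumptions the geometry at infinity was studied in \cite{CS} and \cite{KP}, but to our knowledge $X$ was not even known to be Einstein or real analytic. We settle the question for all Hadamard manifolds (Theorems \ref{main} and \ref{main2}):

{\em every asymptotically harmonic Hadamard manifold is harmonic, and every weakly asymptotically harmonic Hadamard manifold is a product of spaces from} (i)--(iii).

We assume no group action, no lower curvature bound and no strict negativity of the curvature. The question can also be posed for manifolds which merely have no conjugate points. That case is not treated here.

\par The Fourier inversion formula on harmonic manifolds is deduced from harmonicity \cite{BKP}, and our plan is to go in the opposite direction. In Section 2 we show that a non-flat asymptotically harmonic $X$ has bounded geometry and uniformly convex horospheres. In Section 3 we find the behavior of the Green function at infinity and derive a Plancherel formula for the plane waves.

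\par The Taylor coefficients of a plane wave are polynomials in $s$. By the Plancherel formula, those of the heat kernel are then combinations of time derivatives of its value on the diagonal. In Section 4 we compare this with the short time asymptotics and conclude that the volume density is radial.

\section{The geometry of horospheres}

This section provides the geometric estimates for the analysis to follow. The main step is to exclude higher rank.

\subsection{Notation for Hadamard manifolds}

We refer to \cite{E1} and \cite{HI} for the standard facts recalled here. Let $n=\dim X\geq 2$ and let $SX$ be the unit tangent bundle. For $v\in S_xX$ let $\gamma_v$ be the geodesic with $\gamma_v'(0)=v$, and put $v_t:=\gamma_v'(t)$ and
$$b_v(y):=\lim_{t\to\infty}\big(d(y,\gamma_v(t))-t\big)\,.$$
This function is convex and $C^2$. The symmetric endomorphism
$$B(v):=\Hess b_v(x)\geq 0$$
of $T_xX$ depends continuously on $v$, and $B(v)v=0$. If $B_r(v)$ is the Hessian at $x$ of the distance from $\gamma_v(r)$, then (see also \cite{CS}, Section 2)
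\begin{equation}\label{comp}
0\leq B_r(v)-B(v)\leq 1/r\,.
\end{equation}
The vectors asymptotic to $v$ form the $C^1$-submanifold
$$W(v):=\{-\nabla b_v(y)\mid y\in X\}\subset SX\,.$$

Along $\gamma_v$ the tensors $U(t):=B(-v_t)$ and $S(t):=-B(v_t)$ solve the Riccati equation
\begin{equation}\label{ric}
Y'+Y^2+R(\,\cdot\,,v_t)v_t=0\,.
\end{equation}
The norm of a Jacobi field $J$ is a convex function. It is bounded for $t\geq0$ if and only if $J'=SJ$, and $J$ is then called {\em stable}. It is bounded on $\R$ if and only if $J$ is parallel. We set
$$D(v):=B(v)+B(-v),\qquad F(v):=\ker D(v),\qquad E(v):=F(v)^\perp\,.$$
Thus $F(v)$ consists of the initial values of the parallel Jacobi fields. The spaces $F(v_t)$ and $E(v_t)$ are parallel along $\gamma_v$, and $B(\pm v)$ vanishes on $F(v)$ and preserves $E(v)$. Let $\delta(v)>0$ be the determinant of $D(v)$ on $E(v)$. We say that $v$ has {\em rank one} if $F(v)=\R v$. This is an open condition.

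If $X$ is weakly asymptotically harmonic, then $b_v$ is smooth by elliptic regularity, $h(v)=\tr B(v)$, and
$$\L e^{-sb_v}=s(s-h(v))\,e^{-sb_v}\,.$$

\subsection{Contraction and invariant functions}

The computation with the determinant in the next proof goes back to \cite{HKS}.

\begin{lem}\label{contr}
Let $X$ be weakly asymptotically harmonic and $v\in SX$. Then $h(-v)=h(v)$ and $\delta(v_t)=\delta(v)$. There is a $c>0$, depending only on $n$, $h(v)$ and a lower bound for $\delta(v)$, such that $B(v_t)\geq c$ on $E(v_t)$ for all $t$. In particular $\ker B(v)=F(v)$, and a stable field with $J(0)\in E(v)$ satisfies $|J(t)|\leq e^{-ct}|J(0)|$ for $t\geq 0$.
\end{lem}

\begin{proof}
We may assume that $E(v)\neq0$, and we restrict all tensors to $E(v_t)$. By (\ref{ric}) the tensor $D=U-S$ satisfies $D'=-UD-DS$. Hence
$$(\log\det D)'=-\tr U-\tr S=h(v)-h(-v)\,.$$
Since $D\leq h(v)+h(-v)$, the determinant is bounded on $\R$. So the constant on the right is zero. It follows that $d_0\leq D\leq 2h(v)$ for all $t$, where $d_0=\delta(v)(2h(v))^{1-\dim E(v)}$.

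For a stable field $J$ with values in $E(v_t)$ we find
$$\la DJ,J\ra'=-|DJ|^2\leq-d_0\la DJ,J\ra\,.$$
Thus $|J(t+T)|\leq\frac12|J(t)|$ for some $T$ depending only on $d_0$ and $h(v)$. By convexity $|J|'\leq-|J|/(2T)$, which says that $B(v_t)\geq 1/(2T)$.
\end{proof}

The second lemma is a variant of Eberlein's link between geodesic symmetries and holonomy \cite{E2}. We derive it from the following theorem of Bony (\cite{H}, Th.~8.5.11). Let $A$ be a closed subset of a manifold and $Y$ a smooth vector field. If $d\phi_a(Y)=0$ whenever $\phi$ is a $C^2$-function and $\phi|_A$ has a local maximum at $a$, then $A$ is invariant under the flow of $Y$.

\begin{lem}\label{inv}
Let $f:SX\to\R$ be continuous and constant on each $W(v)$, and suppose that $f(-v)=f(v)$. Then $f$ is invariant under parallel transport, and it is locally constant on the set of rank one vectors.
\end{lem}

\begin{proof}
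Let $A$ be a level set of $f$ and suppose that $\phi|_A$ has a local maximum at $v\in S_xX$. The set $A$ contains $W(v)$ and $-W(-v)$. In terms of horizontal and vertical components, $d\phi_v$ therefore vanishes on
$$(e,-B(v)e)\quad\hbox{and}\quad(e,B(-v)e)\qquad(e\in T_xX)\,.$$
Taking differences we see that it vanishes on $0\oplus E(v)$. As $B(v)e\in E(v)$, it vanishes on all $(e,0)$ as well. If $v$ has rank one, this gives $d\phi_v=0$. Hence $A$ is invariant under all horizontal vector fields, and under all vector fields supported in the set of rank one vectors.
\end{proof}

\subsection{Bounded geometry and rank}

From here until the end of Subsection 4.1, $X$ is asymptotically harmonic with $\L b_v=h$.

\begin{lem}\label{bg}
The sectional curvature of $X$ is at least $-h^2$. Each covariant derivative of $R$ is bounded on $X$, and so is each derivative of positive order of $b_v$, uniformly in $v$.
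\end{lem}

\begin{proof}
The trace of (\ref{ric}) reads
\begin{equation}\label{bo}
\Ric(\nabla b_v,\nabla b_v)=-|\Hess b_v|^2\geq-h^2\,,
\end{equation}
which gives the first claim. The injectivity radius is infinite. So by \cite{JK} every point is the center of harmonic coordinates, on a ball of fixed size, in which the metric $g$ is uniformly elliptic and uniformly bounded in $C^{1,\alpha}$.

Suppose that $g$ is uniformly bounded in $C^{k,\alpha}$ for some $k\geq1$; the balls may shrink at each step. Schauder estimates for $g^{ij}\partial_i\partial_jb_v=h$ bound $\nabla b_v$ and $\Hess b_v$ in $C^{k-1,\alpha}$. Let $v$ run through the vectors $e_i$ and $(e_i+e_j)/\sqrt2$, $i<j$, for an orthonormal basis $(e_i)$ at the center. Since $|\Hess b_v|\leq h$, the tensors $\nabla b_v\otimes\nabla b_v$ form a uniformly independent basis of the symmetric tensors on a ball of fixed size. Thus (\ref{bo}) bounds $\Ric$ in $C^{k-1,\alpha}$. In harmonic coordinates
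$$g^{ab}\partial_a\partial_bg_{ij}=-2\Ric_{ij}+Q_{ij}(g,\partial g)\,,$$
so $g$ is bounded in $C^{k+1,\alpha}$. The lemma follows by induction.
\end{proof}

In particular $X$ is flat if $h=0$. We assume from now on that $h>0$.

\begin{prop}\label{rk}
There exists a vector of rank one.
\end{prop}

\begin{proof}
Let $k$ be the minimum of $\dim F$ on $SX$, attained at $v\in S_xX$, and suppose that $k\geq2$. We will tilt $v$ inside $F(v)$ and see that the mean curvature cannot stay constant.

Let $V:=-\nabla b_v$, with flow $\Phi_t$, and put $F_y:=F(V(y))$ and $E_y:=F_y^\perp$. By Lemma \ref{contr}, $F_y$ is the kernel of $\Hess b_v(y)$. Hence
$$O:=\{y\in X\mid\dim F_y=k\}$$
is open and $\Phi_t$-invariant, and $F$ is a smooth distribution on $O$. The fields $t\mapsto d\Phi_t(e)$ are the stable Jacobi fields. So $d\Phi_t$ respects the splitting $F\oplus E$, is isometric on $F$, and contracts $E$ as in Lemma \ref{contr}.

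\par We first integrate $F$, as in \cite{BBE}. For $y\in O$ let $\Pi_y$ be the union of the geodesics parallel to $t\mapsto\Phi_t(y)$. This set is closed and convex, and $\Pi_y\subset\exp_y(F_y)$ by the flat strip theorem. A curve tangent to $F$ keeps its length under $\Phi_t$ for all $t\in\R$, so it lies in $\Pi_y$ if it starts at $y$. Composing the flows of a local frame of $F$, we find a $k$-dimensional submanifold through $y$ inside $\Pi_y$. Hence $\Pi_y$ coincides with $\exp_y(F_y)$ near $y$. It follows that $\Pi_y\cap O$ is a totally geodesic integral manifold of $F$. As $\Pi_y$ is closed, a geodesic segment in $O$ which starts at $y$ tangent to $F_y$ stays in $\Pi_y$.

\par Choose a smooth unit section $Z$ of $F\cap V^\perp$ near $x$. Choose $\rho>0$ such that $\exp_y(uZ(y))\in O$ for $|u|\leq\rho$ and $y$ near $x$. These points lie in $\Pi_y$, and the flat strip theorem gives
\begin{equation}\label{strip}
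\exp_y\big(tV(y)+uZ(y)\big)=\Phi_t\big(\exp_y(uZ(y))\big)\qquad(t\in\R,\ |u|\leq\rho)\,.
\end{equation}
For small $\eps\neq0$ put $T:=\rho/|\eps|$ and consider the geodesic
$$\gamma(t):=\exp_x\big(t(v+\eps Z(x))\big),\qquad 0\leq t\leq T\,.$$
It runs in $\Pi_x\cap O$ with speed $\sqrt{1+\eps^2}$. Let $v^\eps\in S_xX$ be its direction.

Let $e\in E_x$ be a unit vector. Differentiating $y\mapsto\exp_y(t(V+\eps Z))$ in the direction $e$ yields a Jacobi field along $\gamma$. Its $E$-component $J_e$ is again a Jacobi field, because $\Pi_x\cap O$ is totally geodesic. We have
\begin{equation}\label{init}
J_e(0)=e,\qquad-\la J_e'(0),e\ra=\la B(v)e,e\ra-\eps\la\nabla_eZ,e\ra\,.
\end{equation}
By (\ref{strip}), $J_e(t)$ is the image under $d\Phi_t$ of a vector of bounded length in $E$, based on the compact segment $\{\exp_x(uZ(x))\mid|u|\leq\rho\}$. On this segment $\delta\circ V$ has a positive minimum. Therefore
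\begin{equation}\label{dec}
|J_e(t)|\leq Ce^{-ct}\qquad(0\leq t\leq T)
\end{equation}
with $C,c>0$ independent of $\eps$. Note that $e^{-cT/2}=o(\eps^2)$.

If $I$ is a parallel Jacobi field of length one along $\gamma$, then $\la J_e,I\ra$ is an affine function of $t$. By (\ref{dec}) it is $o(\eps^2)$ at $T/2$ and at $T$, and hence also at $0$. So every unit vector of $F(v^\eps)$ is within $o(\eps^2)$ of $F_x$. Since $\dim F(v^\eps)\geq k=\dim F_x$, the same holds with the two spaces interchanged. Now $B(v^\eps)$ vanishes on $F(v^\eps)$ and has trace $h$. Summing over an orthonormal basis of $E_x$, we thus get
\begin{equation}\label{tra}
\sum_e\la B(v^\eps)e,e\ra=h+o(\eps^2)\,.
\end{equation}

Next let $\tilde J$ be the Jacobi field along $\gamma$ with $\tilde J(0)=e$ and $\tilde J(T)=0$. Convexity of $|J_e-\tilde J|$ gives $|J_e'(0)-\tilde J'(0)|\leq|J_e(T)|/T=o(\eps^2)$, and (\ref{comp}) gives
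$$-\la\tilde J'(0),e\ra\geq\sqrt{1+\eps^2}\,\la B(v^\eps)e,e\ra\,.$$
Together with (\ref{init}) and (\ref{tra}) this yields
$$h\sqrt{1+\eps^2}\leq h-\eps\sum_e\la\nabla_eZ,e\ra+o(\eps^2)\,.$$
Averaging over $\pm\eps$ we obtain $h\sqrt{1+\eps^2}\leq h+o(\eps^2)$, which contradicts $h>0$.
\end{proof}

In view of Lemma \ref{bg}, the constancy of $\delta$ in the next statement is a case of \cite{KP}, Th.~1.3. We include the short argument.

\begin{cor}\label{conv}
Every vector has rank one, $\delta$ is constant, and there is a $c>0$ with $B(v)\geq c$ on $v^\perp$ for all $v\in SX$.
\end{cor}

\begin{proof}
Let $f(v)$ be the determinant of $D(v)$ on $v^\perp$. It is even and invariant under the geodesic flow, and it is positive exactly at the rank one vectors. For fixed $r$ the map $B_r$ is Lipschitz on $SX$, because $R$ and $\nabla R$ are bounded. So $f$ is uniformly continuous by (\ref{comp}).

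Consider a compact curve in $W(v)$ which lies over a horosphere of $b_v$ and on which $f>0$. By Lemma \ref{contr} the geodesic flow shrinks its length to zero, so $f$ is constant on it. Thus $f|_{W(v)}$ is locally constant wherever it is positive, and hence constant. By Lemma \ref{inv}, $f$ is locally constant on $\{f>0\}$, and this set is not empty. So $f$ is a positive constant, and Lemma \ref{contr} supplies $c$.
\end{proof}

\subsection{Large spheres}

We keep this constant $c$. For $x\in X$ let $r=d(x,\cdot)$ and $\partial_r=\nabla r$. We write the volume in polar coordinates as $\theta(r,v)\,dr\,dv$, where $dv$ is the rotation invariant probability measure on $S_xX$, and we put
$$q:=\L r-h\,.$$

\begin{lem}\label{sph}
We have $q\geq0$, and $\Hess r\geq c$ on $\partial_r^\perp$. There are constants $C,\kappa>0$, independent of $x$ and $v$, such that for $r\geq2$
$$q\leq Ce^{-2cr},\qquad|\nabla q|\leq Ce^{-cr},\qquad\big|\log\big(e^{-hr}\theta(r,v)/\kappa\big)\big|\leq Ce^{-2cr}\,.$$
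\end{lem}

\begin{proof}
We work on $v_r^\perp$ along $\gamma_v$. The tensor $A=\Hess r$ solves (\ref{ric}), and $c\leq U\leq A\leq U+1/r$ by (\ref{comp}). The difference $M=A-U$ satisfies $M'=-AM-MU$. Hence $|M|\leq Ce^{-2cr}$ for $r\geq1$, and $q=\tr M$.

Let $Y$ be the Jacobi tensor with $Y(0)=0$ and $Y'(0)=1$, so that $\theta$ is a fixed multiple of $\det Y$. Let $Y_+$ be the stable Jacobi tensor with $Y_+(0)=1$; its determinant is $e^{-hr}$. The Wronskian $Y_+^*(A-S)Y$ is constant, equal to $1$. Thus
$$e^{-hr}\det Y=\det(D+M)^{-1}\,,$$
and the estimate for $\theta$ follows because $\det D=\delta$ is constant and $D\geq 2c$.

It remains to treat $\nabla q$. We claim that $T=\nabla^kr$ is bounded on $\{r\geq1\}$ for each $k\geq2$. This is clear for $k=2$, and it holds at $r=1$ by Lemma \ref{bg}. Let $k\geq3$ and assume the claim for lower orders. Then $T$ is symmetric up to bounded terms. Differentiating $|\nabla r|^2=1$ a total of $k-1$ times shows that the components of $T$ with an entry $\partial_r$ are bounded. Differentiating once more gives
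$$\nabla_{\partial_r}T+\sum_{i=1}^kT(\cdot,\dots,A\,\cdot,\dots,\cdot)=O(1)\,,$$
with $A$ in the $i$-th entry. The restriction $T^\perp$ to $\partial_r^\perp$ therefore satisfies $\frac12\partial_r|T^\perp|^2\leq-kc|T^\perp|^2+C|T^\perp|$, and the claim follows.

In particular $\nabla^2q$ is bounded. Taylor's formula on geodesic segments of length $e^{-cr}$ now gives $|\nabla q|\leq Ce^{-cr}$.
\end{proof}

\section{The Fourier transform}

The aim of this section is a Plancherel formula for the plane waves. Fix a base point $o\in X$. For complex-valued $f\in C_c^\infty(X)$ we define
$$\hat f(s,v):=\int_Xf(y)e^{-sb_v(y)}\,dy\qquad(s\in\C,\ v\in S_oX)\,,$$
and we regard $s\mapsto\hat f(s)$ as an entire function with values in $L^2(S_oX)$. We always write
$$\lambda=s(s-h),\qquad\sigma=s-\tfrac h2=\eta+i\mu\quad(\eta,\mu\in\R)\,.$$
An integration by parts gives $\|\nabla f+\frac h2f\nabla b_v\|^2=\|\nabla f\|^2-\frac{h^2}4\|f\|^2$. So the self-adjoint operator $P:=-\L-h^2/4$ on $L^2(X)$ is non-negative, and the resolvent
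$$G_s:=(\lambda-\L)^{-1}=(P+\sigma^2)^{-1}$$
is holomorphic for $\Re s>h/2$.

\subsection{The Green function at infinity}

For real $s$ the kernel $G_s(x,y)$ is positive and symmetric.

\begin{prop}\label{green}
For every sufficiently large real $s$ there is a constant $\beta(s)$ such that $e^{sd(x,y)}G_s(x,y)\to\beta(s)$ as $d(x,y)\to\infty$.
\end{prop}

\begin{proof}
Let $s>h$ and put $H(x,y):=e^{sd(x,y)}G_s(x,y)$. We fix $x$ and regard $H$ and $r=d(x,\cdot)$ as functions of $y$. Constants may depend on $s$ but not on $x$.

By bounded geometry, $G_s(x,\cdot)\leq C$ on $\{r=1\}$. Moreover
$$(\L-\lambda)e^{-sr}=-sq\,e^{-sr}\leq0\,.$$
The maximum principle, applied to the Dirichlet Green functions of large balls, shows that $H\leq C$ for $r\geq1$. With $\mathcal M:=\L-2s\partial_r$ we have
$$\mathcal MH=sqH=:k\,.$$
Interior estimates bound $\nabla H$ for $r\geq2$. Hence $|k|+|\nabla k|\leq Ce^{-cr}$ there, by Lemma \ref{sph}.

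Let $N:=|\nabla H|^2$. Bochner's formula gives
$$\tfrac12\mathcal MN=|\Hess H|^2+(2s\Hess r+\Ric)(\nabla H,\nabla H)+\la\nabla k,\nabla H\ra\,.$$
The term with $\Hess r$ controls the tangential part of $\nabla H$. The radial part is controlled by
$$n|\Hess H|^2\geq(\L H)^2=(2s\partial_rH+k)^2\geq2s^2(\partial_rH)^2-k^2\,.$$
For $s\geq nc$ we get $\frac12\mathcal MN\geq(2sc-h^2-1)N-Ce^{-2cr}$. If $s$ is large enough, we thus have on $\{r\geq2\}$
$$\mathcal MN\geq3scN-Ce^{-cr},\qquad\mathcal Me^{-cr}\leq(3sc-1)e^{-cr},\qquad\mathcal Mr\leq0\,.$$
For a large constant $C'$ and any $\eps>0$, the function $u=N-C'e^{-cr}-\eps r$ then satisfies $\mathcal Mu\geq3scu$. It is negative at $r=2$ and near infinity, so $u\leq0$. Letting $\eps\to0$ and using the symmetry of $H$, we arrive at
\begin{equation}\label{grad}
|\nabla_xH|+|\nabla_yH|\leq Ce^{-cd(x,y)/2}\qquad(d(x,y)\geq2)\,.
\end{equation}

It follows that $f(v):=\lim_{t\to\infty}H(\gamma_v(0),\gamma_v(t))$ exists and is continuous on $SX$. If $v_{xy}\in S_xX$ points towards $y$, then
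$$|H(x,y)-f(v_{xy})|\leq Ce^{-cd(x,y)/2}\,.$$
Let $v\in S_xX$, $y=\gamma_v(t)$ and $t\to\infty$. For any $x'\in X$ we have $v_{x'y}\to-\nabla b_v(x')$, and $H(x',y)-H(x,y)\to0$ by (\ref{grad}). So $f$ is constant on $W(v)$. Since $v_{yx}\in W(-v)$, the symmetry of $H$ gives $f(v)=f(-v)$. Now $f$ is constant by Lemma \ref{inv} and Corollary \ref{conv}.
\end{proof}

\subsection{Complex parameters}

To carry this information up to the line $\Re s=h/2$ we use a multiplier estimate with a growing weight, in the spirit of \cite{DaR}.

\begin{prop}\label{rad}
Let $f\in C_c^\infty(X)$. For $\Re s>h/2$ the functions $v\mapsto e^{sr}(G_sf)(\gamma_v(r))$ converge in $L^2(S_oX)$ as $r\to\infty$, and the limit $w_s^f$ is holomorphic in $s$. For each $s_0>0$ there are a compact set $K\subset X$ and a constant $C$ such that
\begin{equation}\label{mass}
\Big|\,\|G_sf\|^2-\frac\kappa{2\eta}\|w_s^f\|^2\Big|\leq C\|G_sf\|^2_{L^2(K)}\qquad(\eta>0,\ |s|\leq s_0)\,.
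\end{equation}
\end{prop}

\begin{proof}
Let $u=G_sf$ and $r=d(o,\cdot)$. Let $r_0\geq2$ be so large that $f$ is supported in $\{r<r_0-1\}$ and that $q\leq c$ for $r\geq r_0$. One more condition on $r_0$ will appear below. Let $\chi(r)$ be a smooth function which is $0$ for $r\leq r_0$ and $1$ for $r\geq r_0+1$. Put $K:=\{r\leq r_0+2\}$ and $w:=\chi e^{sr}u$, and write $w_r=\partial_rw$. Then
\begin{equation}\label{weq}
(\L-h\partial_r)w=2\sigma w_r+sqw+k\,,
\end{equation}
where $k$ is supported in $\{r_0\leq r\leq r_0+1\}$. By interior estimates $\|k\|\leq C\|u\|_{L^2(K)}$. All integrals over $X$ in this proof refer to the measure $e^{-hr}dy$. By Lemma \ref{sph} it is comparable to $dr\,dv$ on $\{r\geq2\}$.

For $r_1>r_0+1$ we define the weight
$$a(r):=e^{cr}\quad(r\leq r_1),\qquad a(r):=e^{cr_1-2\eta(r-r_1)}\quad(r\geq r_1)\,.$$
Since $u$ and $\nabla u$ are in $L^2(X)$, the function $a(|w|^2+|\nabla w|^2)$ is integrable. The vector field $a\big(\Re(\overline{w_r}\nabla w)-\frac12|\nabla w|^2\partial_r\big)$ has divergence
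$$a\Re\big(\overline{w_r}(\L-h\partial_r)w\big)+a'|w_r|^2+a\Hess r(\nabla w,\nabla\overline w)-\tfrac12(a'+aq)|\nabla w|^2$$
with respect to $e^{-hr}dy$. The field and, by (\ref{weq}), its divergence are integrable, so the latter has integral zero.

The tangential derivatives contribute a non-negative amount, because $ac\geq\frac12(a'+aq)$. Put $\alpha:=2\eta+a'/(2a)$, so that $\alpha\geq c/2$ for $r<r_1$ and $\alpha=\eta$ for $r>r_1$. Inserting (\ref{weq}) we get
$$\int\alpha a|w_r|^2\leq C_1\int e^{-2cr}a\,(|w|^2+|w_r|^2)+\int a|k||w_r|\,.$$
The function $\omega=e^{-2cr}a$ satisfies $\omega'\leq-c\omega$, and $w$ vanishes at $r_0$. An integration by parts along each ray therefore gives
$$\int\omega|w|^2dr\leq4c^{-2}\int\omega|w_r|^2dr\,.$$
Consequently
$$\int(\alpha-C_2e^{-2cr})\,a|w_r|^2\leq\int a|k||w_r|\,,$$
where $C_2$ depends only on $X$ and $s_0$. We require of $r_0$ that $C_2e^{-2cr_0}\leq c/4$. As soon as $C_2e^{-2cr_1}\leq\eta$, the region $r>r_1$ can be dropped on the left. We apply the Cauchy-Schwarz inequality, let $r_1\to\infty$, and obtain
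$$\int_{r_0}^\infty e^{cr}\|w_r(r,\cdot)\|^2_{L^2(S_oX)}\,dr\leq C\|u\|^2_{L^2(K)}$$
with $C$ independent of $s$.

Hence the limit $w_s^f$ exists, and
$$\|w(r,\cdot)-w_s^f\|\leq Ce^{-cr/2}\|u\|_{L^2(K)}\qquad(r\geq r_0)\,.$$
The convergence is locally uniform in $s$, so $w_s^f$ is holomorphic. Taking $r=r_0$ shows that $\|w_s^f\|\leq C\|u\|_{L^2(K)}$. With Lemma \ref{sph} we find for $r\geq r_0+1$
$$\int_{S_oX}|u(\gamma_v(r))|^2\theta(r,v)\,dv=\kappa e^{-2\eta r}\|w_s^f\|^2+O\big(e^{-cr/2}\|u\|^2_{L^2(K)}\big)\,.$$
Integration over $r$ gives (\ref{mass}).
\end{proof}

\begin{cor}\label{far}
The function $\beta$ extends holomorphically to $\Re s>h/2$, and there $w_s^f=\beta(s)\hat f(s)$ for all $f\in C_c^\infty(X)$.
\end{cor}

\begin{proof}
For large real $s$ the formula follows from Proposition \ref{green} and the definition of $b_v$. So for any two test functions $f,g$ the identity
$$w_s^f\int\hat g(s,v)\,dv=\hat f(s)\int w_s^g(v)\,dv$$
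holds for large real $s$, and hence on the whole half plane. If $g\geq0$ has integral one and is supported close to $o$, then $\hat g$ is close to $1$ on any given bounded set of parameters. We can therefore divide by $\int\hat g(s,v)\,dv$.
\end{proof}

\subsection{The Plancherel formula}

Convexity rules out eigenvalues by Rellich's identity, as in \cite{X}.

\begin{lem}\label{noev}
$\L$ has no eigenvalues in $L^2(X)$.
\end{lem}

\begin{proof}
Let $\L u=\tau u$ with $u\in L^2(X)$ real. Then $\nabla u\in L^2(X)$ and $\int(|\nabla u|^2+\tau u^2)=0$. For any $b=b_v$ the vector field
$$\la\nabla b,\nabla u\ra\nabla u-\tfrac12(|\nabla u|^2+\tau u^2)\nabla b$$
has divergence $\Hess b(\nabla u,\nabla u)-\frac h2(|\nabla u|^2+\tau u^2)$. Both are integrable, so $\int\Hess b(\nabla u,\nabla u)=0$. By Corollary \ref{conv}, $\nabla u$ is proportional to $\nabla b_v$ for every $v$. Hence $u$ is constant, and so $u=0$.
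\end{proof}

Let $\nu_f$ be the even measure on $\R$ with $\la\phi(\sqrt P)f,f\ra=\int\phi\,d\nu_f$ for all bounded even Borel functions $\phi$. By Lemma \ref{noev} it has no atoms.

\begin{thm}\label{planch}
There is a non-zero positive Radon measure $m$ on $\R$, without atoms, such that
$$d\nu_f(\mu)=\|\hat f(\tfrac h2+i\mu)\|^2\,dm(\mu)\qquad(f\in C_c^\infty(X))\,.$$
\end{thm}

\begin{proof}
Convergence of measures is tested against $C_c(\R)$. For $\xi\in\R$ we have
\begin{equation}\label{lap}
\frac\sigma{\sigma^2+\xi^2}=\frac12\Big(\frac1{\sigma+i\xi}+\frac1{\sigma-i\xi}\Big)=\int_0^\infty e^{-\sigma t}\cos(t\xi)\,dt\,.
\end{equation}
So the measures $\frac{2\eta}\pi|\sigma|^2|\sigma^2+\xi^2|^{-2}d\mu$ have mass at most $2$. For $\xi\neq0$ they converge, as $\eta\to0$, to the mean of the Dirac measures at $\pm\xi$. By the spectral theorem
$$\frac{2\eta}\pi|\sigma|^2\|G_sf\|^2\,d\mu\longrightarrow d\nu_f\qquad(\eta\to0)\,.$$

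For compact $K\subset X$, formula (\ref{lap}) and the Euclidean Plancherel theorem give
$$\eta\int_\R|\sigma|^2\|G_sf\|^2_{L^2(K)}\,d\mu=2\pi\eta\int_0^\infty e^{-2\eta t}\|\cos(t\sqrt P)f\|^2_{L^2(K)}\,dt\,.$$
This tends to zero with $\eta$. Indeed, $\sqrt P$ has no eigenvalues and the operator $1_K(\sqrt P+i)^{-1}$ is compact. By the RAGE theorem (\cite{RS}, Th.~XI.115), the time averages of $\|e^{\pm it\sqrt P}f\|^2_{L^2(K)}$ then tend to zero.

Put $dm_\eta:=\frac\kappa\pi|\sigma\beta(s)|^2d\mu$. From (\ref{mass}) and Corollary \ref{far} we now get
$$\|\hat f(\tfrac h2+\eta+i\mu)\|^2\,dm_\eta(\mu)\longrightarrow d\nu_f(\mu)\,.$$
The factor in front of $dm_\eta$ converges locally uniformly. On any bounded interval it is bounded away from zero for a suitable $f$. Hence $m_\eta$ has a limit $m$, and the formula follows. The other properties of $m$ are inherited from the measures $\nu_f$.
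\end{proof}

Let $p_t(x,y)$ be the heat kernel of $X$, and let
$$\varphi_s(y):=\int_{S_oX}e^{-sb_v(y)}\,dv\,.$$

\begin{cor}\label{heat}
We have $\varphi_s=\varphi_{h-s}$ for all $s\in\C$. With $s=\frac h2+i\mu$,
\begin{equation}\label{hk}
p_t(o,y)=\int_\R e^{t\lambda}\varphi_s(y)\,dm(\mu)\qquad(t>0,\ y\in X)\,.
\end{equation}
\end{cor}

\begin{proof}
By polarization, the measure $\la\hat f(s),\hat g(s)\ra\,dm(\mu)$ is even and
$$\la e^{t\L}f,g\ra=\int_\R e^{t\lambda}\la\hat f(s),\hat g(s)\ra\,dm(\mu)\,.$$
If $f$ runs through an approximate identity at $y$, then $\hat f(s,v)\to e^{-sb_v(y)}$ boundedly on $\Re s=h/2$.

We first take $f=g$ and $y=o$. This shows that $m$ is even and, by Fatou's lemma, that $\int e^{t\lambda}dm<\infty$ for all $t>0$. Next we concentrate $f$ at $y$ and $g$ at $o$. This gives (\ref{hk}) and shows that $\varphi_s(y)\,dm$ is even. So the entire function $\mu\mapsto\varphi_{h/2+i\mu}(y)-\varphi_{h/2-i\mu}(y)$ vanishes on the support of $m$. As the support is uncountable, the function vanishes identically.
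\end{proof}

\section{Harmonicity}

We now read off the local geometry of $X$ from (\ref{hk}), and then pass to the weakly asymptotically harmonic case.

\subsection{The heat kernel near the diagonal}

Let $\Theta(z)$, $z\in T_oX$, be the volume density in normal coordinates at $o$. We recall the Minakshisundaram-Pleijel expansion (see \cite{BGV}, Ch.~2). There are smooth functions $u_j$, with $u_0=\Theta^{-1/2}$, such that for each $l$ and all large $N$
\begin{equation}\label{mp}
p_t(o,\exp_oz)=(4\pi t)^{-n/2}e^{-|z|^2/4t}\sum_{j=0}^Nt^ju_j(z)+O(t^{l+1})
\end{equation}
as $t\to0$, in the $C^l$-norm near $z=0$. This statement is local, since the heat kernels of two manifolds which share a ball differ inside it by $O(t^\infty)$, with all derivatives.

\begin{thm}\label{main}
Every asymptotically harmonic Hadamard manifold is harmonic.
\end{thm}

\begin{proof}
We may assume that $h>0$. Consider the term of degree $l$ in the Taylor series of $z\mapsto\varphi_s(\exp_oz)$ at $0$. By Lemma \ref{bg} it can be computed under the integral sign, and it is a polynomial in $s$ because $b_v(o)=0$. By Corollary \ref{heat} it is invariant under $s\mapsto h-s$. So it is a polynomial $Q_l(\lambda,z)$ in $\lambda=s(s-h)$. Since $\varphi_0=1$, we have
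\begin{equation}\label{zero}
Q_l(0,z)=0\qquad(l\geq1)\,.
\end{equation}

Let $P_l(t,z)$ be the term of degree $l$ in the Taylor series of $p_t(o,\exp_oz)$, and put
$$p(t):=p_t(o,o)=\int e^{t\lambda}dm\,.$$
The derivatives of $\varphi_s$ near $o$ grow at most polynomially in $\mu$. So we may differentiate (\ref{hk}), and we find
\begin{equation}\label{key}
P_l(t,z)=Q_l(\partial_t,z)\,p(t)\,.
\end{equation}
We have $p(t)\sim(4\pi t)^{-n/2}$ as $t\to0$. All derivatives of $p$ are monotone, so this relation may be differentiated:
\begin{equation}\label{der}
p^{(j)}(t)\sim c_j\,t^{-n/2-j},\qquad c_j\neq0\,.
\end{equation}

Define homogeneous polynomials $A_l(t,\cdot)$ of degree $l$ by the identity of formal power series
\begin{equation}\label{formal}
\sum_lP_l(t,z)=(4\pi t)^{-n/2}e^{-|z|^2/4t}\sum_lA_l(t,z)\,.
\end{equation}
By (\ref{mp}), $A_l(t,\cdot)$ converges as $t\to0$ to the term of degree $l$ in the Taylor series of $\Theta^{-1/2}$.

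We claim that $A_l(t,z)$ depends only on $t$ and $|z|$. This is trivial for $l=0$. Let $l\geq1$, assume the claim in lower degrees, and let $|z|=|z'|$. Put $Q(\lambda):=Q_l(\lambda,z)-Q_l(\lambda,z')$. By (\ref{key}) and (\ref{formal}),
$$Q(\partial_t)p(t)=(4\pi t)^{-n/2}\big(A_l(t,z)-A_l(t,z')\big)=O(t^{-n/2})\,.$$
In view of (\ref{der}) the polynomial $Q$ is constant, and by (\ref{zero}) it is zero. Hence $A_l(t,z)=A_l(t,z')$ for all $t$, as claimed.

Letting $t\to0$ we see that the Taylor series of $\Theta$ is radial, and this holds for every base point $o$. Its quadratic term is $-\frac16\Ric(z,z)$. So $X$ is Einstein, by Schur's lemma if $n\geq3$ and by (\ref{bo}) if $n=2$. Einstein metrics are real analytic \cite{DK}. Therefore $\Theta$ is real analytic on $T_oX$, and hence radial.
\end{proof}

\subsection{Spaces on which the plane waves are eigenfunctions}

We use the holonomy theorem of Berger and Simons \cite{Si}: a complete, simply connected, irreducible Riemannian manifold is symmetric unless its holonomy group is transitive on the unit sphere.

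\begin{thm}\label{main2}
For a Hadamard manifold $X$ the following are equivalent:
\begin{enumerate}
\item All plane waves $e^{-sb_v}$ are $\L$-eigenfunctions.
\item $X$ is weakly asymptotically harmonic.
\item $X$ is a Riemannian product of Euclidean spaces, symmetric spaces of noncompact type and harmonic Hadamard manifolds.
\end{enumerate}
\end{thm}

\begin{proof}
The formula $\L e^{-sb_v}=(s^2-s\L b_v)e^{-sb_v}$ shows that (i) and (ii) are equivalent.

Assume (ii). A Busemann function of a de Rham factor is also one of $X$. So we may suppose that $X$ is irreducible and not flat. The function $h(v)=\tr B(v)$ is continuous and constant on each $W(v)$, and it is even by Lemma \ref{contr}. By Lemma \ref{inv} it is invariant under parallel transport. Hence either $X$ is symmetric or $h$ is constant, and in the second case Theorem \ref{main} applies.

Assume (iii). A Busemann function of a product is a linear combination of Busemann functions of the factors, so it suffices to treat one factor. On a symmetric space the stabilizer of any point at infinity acts transitively, and so $\L b_v$ is constant. On a harmonic manifold the mean curvature of a sphere depends only on its radius (\cite{Be}, Ch.~6), and (\ref{comp}) shows that $\tr B$ is constant.
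\end{proof}

\begin{cor}
A weakly asymptotically harmonic Hadamard manifold is real analytic and has parallel Ricci tensor. If it is irreducible, then it is Einstein.
\end{cor}

Harmonic manifolds of dimension at most five are locally symmetric (\cite{Be}, Ch.~6, and \cite{N}). Thus we also obtain:

\begin{cor}
A weakly asymptotically harmonic Hadamard manifold of dimension $n\leq5$ is a symmetric space. If it is asymptotically harmonic, then up to scaling it is $\R^n$, $H^n(\R)$ or $H^2(\C)$.
\end{cor}

\end{document}
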